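\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar\partial}

\begin{document}
\title[Operator algebraic varieties in the disc]{The isomorphism problem for operator algebraic varieties in the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for multiplier algebras of operator algebraic varieties in the unit disc. More generally, we determine for which inner functions $u$ and $v$ the Banach algebras $H^\infty/uH^\infty$ and $H^\infty/vH^\infty$ are isomorphic. The isomorphisms are exactly the maps induced by certain quasiconformal diffeomorphisms between the regions where $u$ and $v$ are small. The essential requirement is that the dilatation, divided by $u$, satisfies a Carleson condition. We also find the exact Borel complexity of the problem. Isomorphism of the multiplier algebras of Blaschke sequences is bireducible with the relation of finite Hausdorff distance between countable subsets of $\R^{\N}$ in the supremum metric. In particular it is Borel, but it is not reducible to the orbit equivalence relation of any Polish group action.
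\end{abstract}

\maketitle

\section{Introduction}

For $d\in\N\cup\{\infty\}$, the \emph{Drury-Arveson space} $H^2_d$ is the Hilbert space of functions on the unit ball $\mathbb{B}_d$ with reproducing kernel $(1-\langle z,w\rangle)^{-1}$. The common zero sets of families of functions in $H^2_d$ are called \emph{operator algebraic varieties}. Restricting the multipliers of $H^2_d$ to such a variety $V$ produces a Banach algebra $\M_V$. By a theorem of Agler and McCarthy \cite{AM}, these algebras exhaust the multiplier algebras of separable irreducible complete Nevanlinna-Pick spaces. The \emph{isomorphism problem} asks for a geometric relation between $V$ and $W$ that holds exactly when $\M_V$ and $\M_W$ are isomorphic; see the survey \cite{SS}.

For isometric isomorphism and finite $d$, the answer is equivalence under an automorphism of the ball \cite{DRS2}. For algebraic isomorphism there are answers under regularity assumptions. These cover homogeneous varieties \cite{DRS1,Hartz} and well embedded finite Riemann surfaces \cite{APV,ARS,KMS}; see also \cite{Mironov} for discs with self-crossings and \cite{OPS} for finite sets. Without such assumptions the natural guesses are false. A biholomorphism whose coordinates are multipliers need not induce an isomorphism \cite{DRS2,SS}. Being bi-Lipschitz for the pseudohyperbolic metric is necessary, but it is not sufficient \cite{DHS}.

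The difficulty is already present for $d=1$. The proper subvarieties of the disc $\D$ are the \emph{Blaschke sequences}, and $\M_V=H^\infty|_V=H^\infty/B_VH^\infty$, where $B_V$ is the Blaschke product with simple zeros on $V$. Carleson's interpolation theorem identifies the sequences with $\M_V=\ell^\infty$, and Vasyunin \cite{Vas} described $\M_V$ for finite unions of interpolating sequences. We are not aware of a geometric criterion, even a conjectural one, for general sequences.

In this paper we give such a criterion, and it applies to all inner functions. By a \emph{neighborhood} of an inner function $u$ we mean an open subset of $\D$ that contains $\{|u|<\e\}$ for some $\e>0$. We write $dA$ for area measure.

\begin{definition}\label{Definition:equivalence}
Let $u,v$ be nonconstant inner functions. A \emph{Carleson equivalence} from $u$ to $v$ is a $C^1$ diffeomorphism $F$ from a neighborhood $\Omega$ of $u$ onto a neighborhood of $v$ such that
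\begin{enumerate}
\item[(a)] $C^{-1}|u|\le|v\circ F|\le C|u|$ for some constant $C$;
\item[(b)] the differentials of $F$ and $F^{-1}$ are bounded in the hyperbolic metric;
\item[(c)] $\db F=u\nu\,\partial F$ for a bounded function $\nu$ such that $1_\Omega|\nu|^2(1-|z|)^{-1}dA$ is a Carleson measure.
\end{enumerate}
We say that $F$ \emph{induces} a map $\Theta:H^\infty/vH^\infty\to H^\infty/uH^\infty$ if $f\circ F-g=O(|u|)$ on $\Omega$ whenever $\Theta[f]=[g]$.
\end{definition}

\begin{theorem}\label{Theorem:main}
Let $u,v$ be nonconstant inner functions. Every Carleson equivalence from $u$ to $v$ induces a Banach algebra isomorphism from $H^\infty/vH^\infty$ onto $H^\infty/uH^\infty$. Conversely, every such isomorphism is induced by a Carleson equivalence.
\end{theorem}

Isomorphisms of commutative semisimple Banach algebras are automatically bounded. Hence, for Blaschke sequences $V$ and $W$, the algebraic isomorphisms $\M_W\to\M_V$ are the compositions with those bijections $V\to W$ that extend to a Carleson equivalence from $B_V$ to $B_W$. We will see that $F$ cannot always be taken to be conformal, and that the Carleson condition cannot be omitted.

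Quasiconformal maps appear in Rochberg's work on small deformations of uniform algebras on Riemann surfaces \cite{Roch}. The Carleson condition on the dilatation itself comes from the work of Semmes \cite{Semmes}, Astala and Zinsmeister \cite{AZ}, and Fefferman, Kenig and Pipher \cite{FKP}. The main work in Theorem \ref{Theorem:main} is to extract this condition, for the dilatation divided by $u$, from an abstract isomorphism.

Hartz and Lupini \cite{HL} brought Borel complexity theory to bear on the isomorphism problem. They determined the complexity of isometric isomorphism for finite $d$, and proved that for $d=\infty$ algebraic isomorphism is not classifiable by countable structures. Our second result gives the exact complexity of algebraic isomorphism for $d=1$. Let $E_H$ be the relation that holds between two sequences $(x_n)$ and $(y_n)$ of elements of $\R^\N$ when the sets $\{x_n\}$ and $\{y_n\}$ are at finite Hausdorff distance for the metric $\|x-y\|_\infty\in[0,\infty]$.

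\begin{theorem}\label{Theorem:complexity}
The relation $\M_V\cong\M_W$ of algebraic isomorphism, on the space of infinite Blaschke sequences, is Borel bireducible with $E_H$. In particular it is Borel, and it is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group.
\end{theorem}

The inclusion $\D\subset\mathbb{B}_d$ does not change $\M_V$. Thus the last assertion holds for varieties in every dimension, which strengthens \cite[Theorem 1.1]{HL}. We make no other claim about $d\ge2$.

Sections \ref{Section:complexity} and \ref{Section:carleson} contain the tools from descriptive set theory and function theory. The two halves of Theorem \ref{Theorem:main} are proved in Sections \ref{Section:equivalences} and \ref{Section:isomorphisms}. In Section \ref{Section:partial} we show how to assemble an isomorphism from partial ones. This leads to Theorem \ref{Theorem:complexity} in Section \ref{Section:hausdorff}. Measurability is checked in the appendix.

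\section{Borel complexity theory}\label{Section:complexity}

Let $E$ and $E'$ be equivalence relations on standard Borel spaces. One says that $E$ is \emph{Borel reducible} to $E'$ if some Borel map $f$ satisfies $xEy\Leftrightarrow f(x)E'f(y)$. The relations are \emph{bireducible} if each is reducible to the other. We refer to \cite{Gao,Kechris} for background. As in \cite{HL}, spaces of varieties carry the Effros Borel structure.

The relation $E_H$ is clearly Borel. Its restriction to constant sequences is the relation $x-y\in\ell^\infty$ on $\R^\N$. By a theorem of Rosendal \cite{Ros}, every $K_\sigma$ equivalence relation reduces to the latter. This includes the relation $E_1$ of eventual equality of sequences in $2^\N$, which reduces to no orbit equivalence relation of a Polish group \cite{KL}. So the second sentence of Theorem \ref{Theorem:complexity} follows from the first.

The next lemma is a metric variant of Rosendal's theorem.

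\begin{lemma}\label{Lemma:embedding}
Let $\mathsf d:X\times X\to[0,\infty]$ be a lower semicontinuous pseudometric on a Polish space. There is a Borel map $\Phi:X\to\R^\N$ such that
\[
\mathsf d(x,y)-1\le\|\Phi(x)-\Phi(y)\|_\infty\le\mathsf d(x,y)+1 .
\]
\end{lemma}

\begin{proof}
For each $n\in\N$, write $\{\mathsf d>n\}$ as a countable union of open rectangles. Fix one of them, $U\times U'$. For a Borel set $A$, let $N_r(A)$ be the analytic set of points at distance at most $r$ from some point of $A$. We choose Borel sets $A_0=U,A_1,\dots,A_n$ with
\[
\bigcup_{i<j}N_{j-i}(A_i)\subset A_j\subset X\setminus N_{n-j}(U').
\]
At each step the triangle inequality shows that the left side is contained in the right side, so $A_j$ exists by the Lusin separation theorem. The function $\phi(x)=\min(\{n\}\cup\{j:x\in A_j\})$ is $0$ on $U$ and $n$ on $U'$, and $|\phi(x)-\phi(y)|\le\mathsf d(x,y)+1$. Take all these functions as the coordinates of $\Phi$.
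\end{proof}

\section{Carleson measures and inner functions}\label{Section:carleson}

Put $b_\zeta(z)=(z-\zeta)/(1-\bar\zeta z)$ and $\rho(z,\zeta)=|b_\zeta(z)|$, and let $\D(\zeta,r)=\{z:\rho(z,\zeta)<r\}$. We use the notation
\[
\omega=1-|z|^2,\qquad D=\omega\,\partial,\qquad\bar D=\omega\,\db,\qquad d\lambda=\omega^{-2}dA .
\]
For a function $a$ on $\D$ define
\[
[a]_1=\sup_{\zeta\in\D}\int|a|\,(1-|b_\zeta|^2)\,d\lambda,\qquad[a]_2=[\,|a|^2]_1^{1/2}.
\]
Functions on subsets of $\D$ are extended by zero. These norms are M\"obius invariant, and $[ab]_1\le[a]_2[b]_2$. The quantity $[a]_1$ is comparable to the Carleson norm of $|a|\omega^{-1}dA$ \cite[Lemma VI.3.3]{Garnett}. In this section $C$ and $c$ are absolute positive constants.

\begin{fact}\label{Fact:classical}\
\begin{enumerate}
\item If $f\in H^\infty$, then $[Df]_2\le C\|f\|_\infty$.
\item If $f$ is holomorphic and $f(0)=f'(0)=0$, then $\|f\|_{\mathrm{BMO}}\le C[\omega^2f'']_2$.
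\item Up to an additive constant, every $f\in\mathrm{BMOA}$ is $f_1+if_2$, where $f_j$ is holomorphic and $|\operatorname{Re}f_j|\le C\|f\|_{\mathrm{BMO}}$.
\item If $a$ is bounded and $[a]_1<\infty$, then $\bar Dr=a$ has a continuous weak solution with $|r|\le C([a]_1+\|a\|_\infty)$ on $\D$.
\end{enumerate}
\end{fact}

For (1) and (3) see \cite[Chapter VI]{Garnett}, and for (2) see \cite{ANZ}. When $a$ has compact support, Carleson's theorem \cite[Theorem VIII.1.1]{Garnett} gives (4) on the circle. The Cauchy--Pompeiu formula then gives the bound at $0$, and M\"obius invariance gives it everywhere. The general case follows by normal families.

\begin{lemma}\label{Lemma:energy}
If $\phi\in C^1_c(\D)$, then $[D\phi]_2^2\le[\bar D\phi]_2^2+2\|\phi\|_\infty[\bar D\phi]_1$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
\int(|\partial\phi|^2-|\db\phi|^2)\,\omega\,dA=-\int|\phi|^2dA-2\operatorname{Re}\int\bar z\,\bar\phi\,\db\phi\,dA\le2\|\phi\|_\infty[\bar D\phi]_1 .
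\]
Apply this to $\phi\circ b_\zeta^{-1}$ for every $\zeta$.
\end{proof}

We need a form of Carleson's contour construction. It will matter that the constant in (2) is independent of $\e$, as in Bourgain's version \cite{Bourgain}.

\begin{lemma}\label{Lemma:cutoff}
For $0<\e<1$ there are $\delta>0$ and $C_\e$ with the following property. For every inner function $u$ there are smooth functions $\chi,\tilde\chi:\D\to[0,1]$ such that
\begin{enumerate}
\item $|u|+|Du|\le\e$ on the support of $\chi$;
\item $|D\chi|\le C$ and $[1_{\{0<\chi<1\}}]_1\le C$;
\item $[1_{\{|u|<\delta,\ \chi<1\}}]_1\le C_\e$;
\item $\tilde\chi$ is supported in $\{|u|\le\e\}$, equals $1$ on $\{|u|<\delta/2\}$, and satisfies $\|D\tilde\chi\|_\infty+[D\tilde\chi]_1\le C_\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a dyadic arc $I$ let $S_I$ be its Carleson square, with $S_{\mathbb T}=\D$. Let $T_I$ be the inner half of $S_I$, so that the sets $T_I$ tile $\D$. Let $s_I$ be the supremum of $|u|$ over the hyperbolic $2$-neighborhood of $T_I$. Choose $c$ so that $s_I<c\e$ implies $|u|+|Du|\le\e$ on the closed $1$-neighborhood of $T_I$.

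Call $I$ \emph{large} if $s_I\ge c\e$ and \emph{small} if $s_I<2\delta$. If $I$ is large, the three circles theorem bounds $\sup_{T_I}|u|$ from below in terms of $\e$. By the minimum modulus theorem \cite[Theorem VIII.3.2]{Garnett}, we can then choose $\delta<c\e/2$, depending only on $\e$, so that the radial projection of $S_I\cap\{|u|<2\delta\}$ has length at most $|I|/2$. Hence small arcs cover at most half of any large arc.

Declare small arcs \emph{on} and large arcs \emph{off}. Any other arc has the status of its parent, and is off if it is $\mathbb T$. A \emph{top} is $\mathbb T$, or an arc whose status differs from that of its parent. Apart from $\mathbb T$, nested consecutive tops are alternately small and large. So the tops contained in a dyadic arc $I$ have total length at most $C|I|$. Therefore arc length on the union $\Gamma$ of the sets $\D\cap\partial S_J$, for $J$ a top, is a Carleson measure of norm at most $C$. It follows that the indicator of the hyperbolic $1$-neighborhood of $\Gamma$ has $[\,\cdot\,]_1\le C$.

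Let $E$ be the union of the sets $T_I$ with $I$ on. Its boundary in $\D$ lies in $\Gamma$. Let $\chi$ be the invariant convolution of $1_E$ with a smooth radial probability density of hyperbolic radius $1$. Then (1) and (2) hold.

If $|u(z)|<\delta$ and $\chi(z)<1$, then $z$ is within distance $1$ of some $T_I$ with $s_I\ge2\delta$. So $u$ oscillates by at least $\delta$ on a disc of fixed hyperbolic radius about $z$. The integral of $|Du|^2d\lambda$ over a slightly larger disc is then at least $c\delta^2$. Now (3) follows from Fact \ref{Fact:classical}(1) and Fubini's theorem. For (4) take $\tilde\chi=1-(1-\chi)(1-\tau(|u|))$, where $\tau$ is a smooth function with values in $[0,1]$, equal to $1$ on $[0,\delta/2]$ and to $0$ on $[3\delta/4,1]$.
\end{proof}

The following consequence is due to Carleson.

\begin{corollary}\label{Corollary:patching}
If $h$ is holomorphic on $\{|u|<\e\}$ and $|h|\le1$, there is $g\in H^\infty$ with $g-h=O(|u|)$ whose norm is bounded in terms of $\e$ only.
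\end{corollary}

\begin{proof}
Take $\tilde\chi$ for $\e/2$, solve $\bar Dr=h\bar D\tilde\chi/u$, and put $g=\tilde\chi h-ur$.
\end{proof}

To obtain compact supports we use $\eta_t=\eta(-\log\omega-t)$ for $t\ge-1$. Here $\eta$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $\eta_{-1}=0$, $|D\eta_t|\le C$ and $[1_{\{0<\eta_t<1\}}]_1\le C$.

Finally we recall two operators from Teichm\"uller theory; compare \cite{Ahlfors}. For bounded $\beta$ put
\[
P\beta(z)=\frac{3\,\omega(z)^2}{\pi}\int\frac{\beta(\zeta)\,dA(\zeta)}{(1-\bar z\zeta)^4},\qquad
R\beta(z)=\frac{\omega(z)^3}{\pi}\int\frac{\beta(\zeta)\,dA(\zeta)}{(z-\zeta)(1-\bar z\zeta)^3}.
\]
Differentiation, and the change of variable $\zeta\mapsto b_z(\zeta)$, give
\begin{equation}\label{eq:PR}
\db R\beta=\beta-P\beta,\qquad|P\beta|\le3\|\beta\|_\infty,\qquad|R\beta|\le2\omega\|\beta\|_\infty .
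\end{equation}

\begin{lemma}\label{Lemma:duality}
Let $\beta$ be bounded with compact support in $\D$. Suppose that
\[
\Big|\int\beta\,g'\,k\,b_\zeta'\,dA\Big|\le M\|g\|_\infty\|k\|_\infty\qquad(g,k\in H^\infty,\ \zeta\in\D).
\]
Then $[P\beta]_2\le CM$.
\end{lemma}

\begin{proof}
Fact \ref{Fact:classical}(3) and the identity $f_j'=e^{-f_j}(e^{f_j})'$ give $|\int\beta g'dA|\le CM\|g\|_{\mathrm{BMO}}$ for $g\in\mathrm{BMOA}$. This device is taken from \cite{Dyakonov}.

Write $\overline{P\beta}=\omega^2\varphi$, where $\varphi=\sum\varphi_nz^n$ is holomorphic near $\overline\D$. In particular $[P\beta]_2<\infty$. Let $g=\sum\varphi_nz^{n+1}/((n+1)(n+2))$. Since $(zg)''=\varphi$, Fact \ref{Fact:classical}(2) gives $\|g\|_{\mathrm{BMO}}\le C[P\beta]_2$. The reproducing formula for the weight $\omega^2$ shows that $\int\beta g'dA=\int(P\beta)g'dA$. Hence
\begin{align*}
\int|P\beta|^2\omega\,d\lambda&=\sum_n\frac{6\pi|\varphi_n|^2}{(n+1)(n+2)(n+3)(n+4)}\\
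&\le\sum_n\frac{6\pi|\varphi_n|^2}{(n+1)(n+2)^2(n+3)}=3\int\beta g'dA\le CM[P\beta]_2 .
\end{align*}
For an automorphism $m$ of $\D$, the substitution $\beta\mapsto(\beta\circ m)\overline{m'}/m'$ commutes with $P$ and preserves the hypothesis. Taking the supremum over $m$ gives $[P\beta]_2^2\le CM[P\beta]_2$.
\end{proof}

\section{Carleson equivalences}\label{Section:equivalences}

Fix a Carleson equivalence $F:\Omega\to\Omega'$ from $u$ to $v$. In this section constants may depend on $F$. By (a), the restriction of $F$ to a smaller neighborhood of $u$ is again a Carleson equivalence.

\begin{proposition}\label{Proposition:composition}
For $f\in H^\infty$ there is $g\in H^\infty$ with $\|g\|_\infty\le C\|f\|_\infty$ and $g-f\circ F=O(|u|)$ on $\Omega$.
\end{proposition}

\begin{proof}
Assume $\|f\|_\infty\le1$. Choose $\e$ with $\{|u|\le\e\}\subset\Omega$ and $\e\|\nu\|_\infty\le1/4$, and take $\tilde\chi$ from Lemma \ref{Lemma:cutoff}. Let $\psi$ be $\tilde\chi\eta_t$ or $\tilde\chi$, and let $\phi=\psi\cdot(f\circ F)$. Then
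\begin{equation}\label{eq:beltrami}
\bar D\phi=u\nu\,D\phi+(f\circ F)(\bar D\psi-u\nu\,D\psi).
\end{equation}
For $\psi=\tilde\chi\eta_t$ the number $X=[D\phi]_2$ is finite, and Lemma \ref{Lemma:energy} gives
\[
X^2\le(X/4+C)^2+2([\nu]_2X+C).
\]
So $X$ is bounded independently of $t$. Letting $t\to\infty$, we get $[D\phi]_2\le C$ for $\psi=\tilde\chi$.

For this $\psi$, the function $D\phi$ is bounded by (b), and $D\psi$ vanishes on $\{|u|<\delta/2\}$. Thus \eqref{eq:beltrami} shows that $\bar D\phi=ua$ with $\|a\|_\infty+[a]_1\le C$. Solve $\bar Dr=a$ by Fact \ref{Fact:classical}(4), and put $g=\phi-ur$.
\end{proof}

The next lemma is a local counterpart of the group property in \cite{AZ,FKP}.

\begin{lemma}\label{Lemma:inverse}
The restriction of $F^{-1}$ to a sufficiently small neighborhood of $v$ is a Carleson equivalence from $v$ to $u$.
\end{lemma}

\begin{proof}
The dilatations of $F$ and $F^{-1}$ have equal moduli at corresponding points. So we only need the Carleson condition for $\tilde\nu=\nu\circ F^{-1}$ near $v$.

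Let $G$ be the Green potential of $|\nu|^2d\lambda$ in $\D$. By (c) both $G$ and $\omega^2\Delta G$ are bounded, and hence so is $DG$. The function $\Psi=e^{-G}$ is $C^1$, both $\Psi$ and $D\Psi$ are bounded, and
\[
\Delta\Psi\,dA=m\,d\lambda,\qquad\text{where}\quad m\ge c(|\nu|^2+|D\Psi|^2).
\]
Take $\tilde\chi$ from Lemma \ref{Lemma:cutoff} for $v$ and a small $\e$. Put $\psi=\tilde\chi\eta_t$ and $\tilde\Psi=\Psi\circ F^{-1}$. Integrating by parts and changing variables, we get
\[
J:=\int m\cdot((\psi\omega)\circ F)\,d\lambda=-\int\mathsf A\nabla\tilde\Psi\cdot\nabla(\psi\omega)\,dA .
\]
Here $\mathsf A=(dF\,dF^{T}/\det dF)\circ F^{-1}$, so $|\mathsf A-I|\le C\e|\tilde\nu|$ on the support of $\psi$.

We split the last integral into three terms. The term containing $\omega\nabla\psi$ is at most $C\int|\nabla\psi|dA\le C_\e$ in modulus. The term $\int\psi\nabla\tilde\Psi\cdot\nabla\omega\,dA$ equals $-\int\tilde\Psi(\nabla\psi\cdot\nabla\omega-4\psi)dA$, so it has the same bound. By (b), the remaining term is at most
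\[
C\e\int|\tilde\nu|\,|D\tilde\Psi|\,\psi\omega\,d\lambda\le C\e J .
\]
Since $J$ is finite, $J\le C_\e$ once $C\e\le1/2$. Letting $t\to\infty$ gives $\int_{\{|v|<\delta/2\}}|\tilde\nu|^2\omega\,d\lambda\le C_\e$. The argument applies with the same constants to $b_\zeta\circ F$ and $v\circ b_\zeta^{-1}$ for every $\zeta$. This is the Carleson condition.
\end{proof}

A function in $H^\infty$ that is $O(|u|)$ on a neighborhood of $u$ belongs to $uH^\infty$. Hence $g$ in Proposition \ref{Proposition:composition} is unique modulo $uH^\infty$, and $f\mapsto[g]$ is a bounded homomorphism. It vanishes on $vH^\infty$ by (a). By Lemma \ref{Lemma:inverse}, $F^{-1}$ gives a homomorphism in the other direction, and uniqueness shows that the two are mutually inverse. This proves the first half of Theorem \ref{Theorem:main}.

\section{Isomorphisms of quotient algebras}\label{Section:isomorphisms}

Fix an isomorphism $\Theta:H^\infty/vH^\infty\to H^\infty/uH^\infty$ and a number $L$ larger than $\|\Theta\|$ and $\|\Theta^{-1}\|$. Constants now depend only on $L$. Call $(g,f)\in H^\infty\times H^\infty$ a \emph{pair} if $[g]=\Theta[f]$. Pairs form an algebra. Either member of a pair can be prescribed, and the other chosen with at most $L$ times its norm. Define
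\[
\gamma(z,w)=\sup\{|g(z)-f(w)|:(g,f)\text{ is a pair},\ \|g\|_\infty,\|f\|_\infty\le1\}.
\]
Testing on $(u,0)$, on $(0,v)$, and on pairs containing a M\"obius map gives
\begin{equation}\label{eq:gamma}
\begin{gathered}
|u(z)|,|v(w)|\le\gamma(z,w),\qquad\rho(w,w')\le L(\gamma(z,w)+\gamma(z,w')),\\
\rho(z,z')\le L(\gamma(z,w)+\gamma(z',w)).
\end{gathered}
\end{equation}
By the Schwarz lemma, $\gamma$ is $2$-Lipschitz for $\rho$ in each variable. We look for a Carleson equivalence with $\gamma(z,F(z))\le C|u(z)|$, since such a map induces $\Theta$. We first find it locally.

\begin{lemma}\label{Lemma:charts}
There are $\e_0,r_0>0$ such that, whenever $|u(z_0)|<\e_0$, there is a conformal map $F:\D(z_0,r_0)\to\D$ with hyperbolic derivative between $c$ and $C$ and
\[
\gamma(z,F(z))\le C\min\{|u(z)|,|v(F(z))|\}.
\]
\end{lemma}

\begin{proof}
We may assume $z_0=0$. Let $Z$ be the coordinate function, and take a pair $(Z,\psi)$ with $\|\psi\|_\infty\le L$. Let $(g,f)$ be a pair of norm at most $C$, and let $|z|\le1/2$. Write $g=g(z)+(Z-z)g_1$ and complete $g_1$ to a pair $(g_1,f_1)$. Since $v$ is inner, we obtain
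\begin{equation}\label{eq:division}
f=g(z)+(\psi-z)f_1+vf_2,\qquad\|f_1\|_\infty,\|f_2\|_\infty\le C .
\end{equation}

Let $s>0$ be small. If $|\psi|+|v|\ge s$ on $\D$, the corona theorem bounds the inverse of $[\psi]$ in terms of $s$ and $L$. Applying $\Theta$, we get $Zk_1+uk_2=1$ with $\|k_2\|_\infty$ bounded in the same terms. This is impossible at $0$ if $\e_0$ is small enough. So, after a M\"obius change of variable in the second disc, $|\psi(0)|+|v(0)|<s$.

Take $f=Z$ and $z=0$ in \eqref{eq:division}, and differentiate at $0$. This gives $1\le C(|\psi'(0)|+|v'(0)|+s)$. Replacing $\psi$ by $\psi+v$ if necessary, we have $|\psi'(0)|\ge c$, and \eqref{eq:division} still holds. For small $s$ and $r_0$, the function $\psi$ therefore has a conformal inverse $F$ on $\{|z|<r_0\}$, with $c\le|F'|\le C$ and $|F|\le C(r_0+s)$.

Let $w=F(z)$. Evaluating \eqref{eq:division} at $w$ gives
\[
\gamma(z,w)\le C|v(w)|\le C(r_0+s).
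\]
It remains to show that $|v(w)|\le C|u(z)|$. Write $\psi-z=(Z-w)\psi_1$, so that $|\psi_1(w)|\ge c$. Take a pair $(g,\psi_1)$ of norm at most $C$. If $r_0+s$ is small, then $|g(z)|\ge c/2$. By \eqref{eq:division},
\[
\psi_1\,(1-(Z-w)f_1)\equiv g(z)\pmod v .
\]
So $[\psi_1]$ has an inverse of norm at most $C$. Now $Z-w$ divides $v-v(w)$, so the constant $v(w)$ is congruent modulo $v$ to $(\psi-z)k$ with $\|k\|_\infty\le C$. Applying $\Theta$ gives $v(w)=(Z-z)k_3+uk_4$ with $\|k_4\|_\infty\le C$. Evaluate this at $z$.
\end{proof}

We call these maps \emph{charts}. Gluing them gives a dilatation that is $O(|u|)$. We will then correct the glued map so that the quotient is, essentially, in the range of $P$, where Lemma \ref{Lemma:duality} applies.

\begin{proposition}\label{Proposition:gluing}
For sufficiently small $\e>0$ there are $\delta>0$ and a $C^1$ map $F$ from $U=\{|u|+|Du|<3\e\}$ to $\D$ such that
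\begin{enumerate}
\item $\gamma(z,F(z))\le C|u(z)|$ and $|u|\le C|v\circ F|$;
\item in the hyperbolic metric, $dF$ and its inverse are bounded, and $dF$ is uniformly H\"older continuous on discs contained in $U$;
\item $\db F=u\nu\,\partial F$, where $\nu$ is bounded and $[\nu1_{\{|u|<\delta\}}]_2<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
The constants in this proof do not depend on $\e$ or on the parameter $t$ below.

\emph{Gluing.} Choose a maximal $r_0/10$-separated set $\{z_j\}$ in $\{|u|<\e_0\}$, with charts $G_j$ at these points. Choose a partition of unity $(\theta_j)$ on $\{|u|<\e_0\}$, subordinate to the discs $\D(z_j,r_0/4)$, with uniformly bounded hyperbolic derivatives up to order three. Put $G=\sum\theta_jG_j$.

By \eqref{eq:gamma}, $\rho(G_j,G_k)\le C|u|$ where both are defined. Decreasing $\e_0$ and $r_0$ beforehand, we may assume that this is at most $1/2$. Thus $(G_j-G_k)/u$ is holomorphic and $O(1-|G_k|)$. Near a point $z$ in the support of $\theta_k$ we therefore have
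\[
G=G_k+uh,\qquad h=\sum_j\theta_j\frac{G_j-G_k}{u}.
\]
Measure lengths near $z$ in units of $1-|z|$, and near $G_k(z)$ in units of $1-|G_k(z)|$. In these units $h$ and its derivatives up to order three are bounded. On $U$ we get $\partial G=(1+O(\e))G_k'$ and $\db G=u\,\db h$. Define $\nu_0$ and $a$ on $U$ by
\[
\db G=u\nu_0\,\partial G,\qquad\db\partial G=a\,\partial G .
\]
Then $|\nu_0|\le C$ and $\omega|a|\le C\e$. The hyperbolic gradients of $\nu_0$ and $\omega a$ are at most $C$.

\emph{Correction.} Take $\chi$ and $\delta$ from Lemma \ref{Lemma:cutoff}, and put $\chi_t=\chi\eta_t$. This function has compact support in $U$, and $E=\{0<\chi_t<1\}$ satisfies $[1_E]_1\le C$. By \eqref{eq:PR} and the contraction principle, for small $\e$ the system
\[
\beta_t=\chi_t(\nu_0+a\xi_t),\qquad\xi_t=-R\beta_t
\]
has a unique solution with $\beta_t$ bounded and continuous. We have $|\beta_t|\le C$, $|\xi_t|\le C\omega$ and $\db\xi_t=P\beta_t-\beta_t$. The map $t\mapsto\beta_t$ is continuous in the supremum norm, and $\beta_{-1}=0$. Since the supports stay in a compact set while $t$ is bounded, $N(t)=[P\beta_t]_2$ is finite and continuous, with $N(-1)=0$.

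In local units, interior estimates for $\db$ bound $\xi_t$ in $C^{1/2}$, and hence they bound $\beta_t$ in $C^{1/2}$. The function $\omega^{-2}P\beta_t$ is antiholomorphic. A second application of the interior estimates therefore bounds $\xi_t$ in $C^{1,1/2}$.

Define $F_t=G+u\xi_t\,\partial G$ on $U$. Locally $F_t=G_k+uh_t$, where $h_t$ is bounded in $C^{1,1/2}$ in local units. So $F_t$ maps $U$ into $\D$, and $\rho(F_t,G_k)\le C|u|$. In particular $\gamma(z,F_t(z))\le C|u(z)|$. Moreover $\kappa=\partial G/\partial F_t=1+O(\e)$, and
\[
\db F_t=u\,\kappa\sigma_t\,\partial F_t,\qquad\text{where}\quad\sigma_t=\nu_0+a\xi_t+\db\xi_t .
\]
The function $\sigma_t$ is bounded by $C$, and it equals $P\beta_t$ where $\chi_t=1$.

\emph{The estimate for $N=N(t)$.} Let $\|g\|_\infty\le1$, and take a pair $(g,f)$ with $\|f\|_\infty\le L$. Write $f\circ F_t=g+ur$ on $U$. The local formula
\[
r=\frac{f\circ G_k-g}{u}+h_t\int_0^1f'(G_k+\tau uh_t)\,d\tau
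\]
shows that $r$ is $C^1$ and $|r|+|Dr|+|\bar Dr|\le C$. By the chain rule,
\begin{equation}\label{eq:r}
\db r=\kappa\sigma_t\,(g'+\partial(ur)).
\end{equation}
Put $\phi=\chi_tur$ and $X=[D\phi]_2<\infty$. The gradient of $\chi_t$ vanishes off $E$, so \eqref{eq:r} gives
\[
|\phi|\le C\e,\qquad|\bar D\phi|\le C\e\big(1_E+|P\beta_t|(|Dg|+|D\phi|)\big).
\]
Lemma \ref{Lemma:energy} and Fact \ref{Fact:classical}(1) yield $X^2\le C\e^2(1+X)^2+C\e^2(1+N)(1+X)$. For small $\e$ it follows that
\begin{equation}\label{eq:X}
X\le C\e(1+N).
\end{equation}

Now consider
\[
e=\beta_tg'-\db\big(\chi_t(r-\xi_tg')\big).
\]
It vanishes where $\chi_t=0$, and $\omega|e|\le C$ on $E$. Where $\chi_t=1$, equation \eqref{eq:r} gives
\[
e=(P\beta_t)g'-\db r=P\beta_t\cdot\big((1-\kappa)g'-\kappa\,\partial\phi\big).
\]
Hence, by \eqref{eq:X}, $[\omega e]_1\le C+CN(\e+X)\le C+C\e(1+N)^2$. The function $\chi_t(r-\xi_tg')$ has compact support. So for $k\in H^\infty$ and $\zeta\in\D$,
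\[
\Big|\int\beta_tg'k\,b_\zeta'\,dA\Big|=\Big|\int e\,k\,b_\zeta'\,dA\Big|\le\|k\|_\infty[\omega e]_1 .
\]
Lemma \ref{Lemma:duality} now gives a constant $C_1$ such that
\[
N(t)\le C_1\big(1+\e(1+N(t))^2\big)\qquad\text{for all }t .
\]
If $\e(1+2C_1)^2<1$, then $N$ omits the value $2C_1$. By continuity, $N(t)<2C_1$ for all $t$.

\emph{The limit.} Along a sequence $t\to\infty$, the functions $\xi_t$ converge locally in $C^1$. Let $F$ and $\nu$ be the limits of $F_t$ and $\kappa\sigma_t$. Then (2) and the first inequality in (1) hold. Fatou's lemma gives $[\nu1_{\{\chi=1\}}]_2\le C$, and (3) follows from Lemma \ref{Lemma:cutoff}(3).

Finally, $(v\circ G_k)/u$ is holomorphic and its modulus lies between $c$ and $C$. So for $z\in U$ we have $|Dv|\le C\e$ at $G_k(z)$, and therefore within hyperbolic distance $O(\e)$ of that point. Thus $|v\circ F|\ge|v\circ G_k|-C\e|u|\ge(c-C\e)|u|$, which completes (1).
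\end{proof}

\begin{proof}[Proof of the second half of Theorem \ref{Theorem:main}]
Fix $\e,\delta,F$ as in Proposition \ref{Proposition:gluing}. Let $\delta_1\le\delta$ be a sufficiently small multiple of $\e^2$. Suppose that a component $O$ of $\{|u|<\delta_1\}$ is not contained in $U$. Then $|Du(z_0)|\ge2\e$ for some $z_0\in O$. By Taylor's formula, $|u|>\delta_1$ on the boundary of $\D(z_0,2\delta_1/\e)$. So $O$ lies in the domain of a chart at $z_0$, and we redefine $F$ on $O$ to be that chart. Now $F$ has properties (1)--(3) on all of $\{|u|<\delta_1\}$.

By (2) and the inverse function theorem there is $r_1>0$ with the following property. If $|u(z)|<\delta_1/2$ and $r\le r_1$, then $F$ is defined and injective on $\D(z,r)$, and the image contains $\D(F(z),cr)$. Let $\Omega=\{|u|<\delta_2\}$ with $\delta_2$ small. If $z,z'\in\Omega$ and $F(z)=F(z')$, then $\rho(z,z')\le C\delta_2<r_1$ by \eqref{eq:gamma}. So $F$ is injective on $\Omega$.

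Suppose that $|v(w)|<\delta_3$, with $\delta_3$ much smaller than $\delta_2$. Lemma \ref{Lemma:charts}, applied to $\Theta^{-1}$, gives $z$ with $\gamma(z,w)\le C\delta_3$. By \eqref{eq:gamma}, both $|u(z)|$ and $\rho(F(z),w)$ are $O(\delta_3)$. Hence $w=F(z')$ with $\rho(z,z')=O(\delta_3)$, and then $z'\in\Omega$. So $F(\Omega)$ is a neighborhood of $v$. Conditions (a)--(c) follow from (1)--(3) and \eqref{eq:gamma}.
\end{proof}

We close this section with the two examples promised in the introduction. Let $u=\prod_{n\ge4}b_{a_n}^n$, where the discs $\{|b_{a_n}|^n<1-2^{-n}\}$ are disjoint. On the $n$th disc $|u|$ is comparable to $|b_{a_n}|^n$, and off these discs $|u|\ge1/2$. We use $b_{a_n}$ as the coordinate on the $n$th disc. By Corollary \ref{Corollary:patching}, $H^\infty/uH^\infty$ is isomorphic to the $\ell^\infty$-product of the algebras $H^\infty/z^nH^\infty$.

The substitution $z\mapsto z+z^{n-1}$ acts on the $n$th factor by $f\mapsto f+f'(0)z^{n-1}$. Together these maps give a bounded automorphism. If a holomorphic $F$ induced it, then for some $\e>0$ and all $n$ there would be a function $z+z^{n-1}+O(z^n)$ of modulus at most $1$ on $\{|z|<\e^{1/n}\}$. This forces $\e^{2/n}+\e^2\le1$, which fails for large $n$.

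Next, on the $n$th disc put
\[
F(z)=z+\sum_{1\le2^j\le n/2}2^{-j}z^{n-2^j}\big(1-|z|^{2^{j+1}}\big)^2 .
\]
Summing over $j$ gives, uniformly in $n$,
\[
|F-z|\le C\omega|z|^{n/2},\qquad|\partial F-1|\le C(1+n\omega)|z|^{n/2-1},\qquad|\db F|\le C|z|^n .
\]
So on a small neighborhood of $u$ the map $F$ satisfies Definition \ref{Definition:equivalence} with $v=u$, except possibly for the Carleson condition. If $g-f\circ F=O(|z|^n)$, then $\hat g(n-1)=\hat f(n-1)+\sum_j\hat f(2^j)$. Every $\ell^2$ sequence is $(\hat f(2^j))_j$ for some $f\in H^\infty$ \cite{Fournier}, so these functionals are not uniformly bounded. Thus $F$ induces no isomorphism.

\section{Partial isomorphisms of Blaschke sequences}\label{Section:partial}

From now on $V$ and $W$ are infinite Blaschke sequences. We write $\|f\|_S$ for the least norm of an $H^\infty$ extension of a function $f$ on $S$. For $x,x'\in V$ let $x\sim_\e x'$ mean that the two points lie in the same component of $\{|B_V|<\e\}$. The following is classical.

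\begin{lemma}\label{Lemma:summands}\
\begin{enumerate}
\item If $\|1_S\|_V\le K$, then $S$ is $\sim_\e$-saturated for $\e=1/(4K^2+4K)$.
\item If $(S_j)$ is a partition of $V$ into $\sim_\e$-saturated sets, then $\|f\|_V\le C_\e\sup_j\|f\|_{S_j}$. In particular $\M_V$ is isomorphic to the $\ell^\infty$-product $\prod_j\M_{S_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e$ extends $1_S$ and has norm at most $K$, then $|e^2-e|\le(K^2+K)|B_V|<1/4$ on $\{|B_V|<\e\}$. So $\operatorname{Re}e\ne1/2$ there, which proves (1). For (2), apply Corollary \ref{Corollary:patching} to a function that equals a minimal extension of $f|_{S_j}$ on each component meeting $S_j$, and is zero on the other components.
\end{proof}

Let $K\ge1$. A \emph{$K$-map} from $V$ to $W$ is a bijection $F$ from a subset of $V$ onto a subset of $W$ such that
\[
\|f\circ F\|_V\le K\|f\|_W,\qquad\|g\circ F^{-1}\|_W\le K\|g\|_V
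\]
for all $f$ and $g$, where the compositions are extended by zero. Suitably normalized tails of $B_W$ are finitely supported on $W$ and tend to $1$ pointwise. So it suffices to test these inequalities on finitely supported functions. Consequently the graphs of $K$-maps form a compact subset of $2^{V\times W}$.

Constants multiply under composition, and the identity of a nonempty set $S$ is a $\|1_S\|$-map. By Theorem \ref{Theorem:main}, the isomorphisms $\M_W\to\M_V$ correspond to the bijections $V\to W$ that are $K$-maps for some $K$.

Given $K$, Lemma \ref{Lemma:summands} allows us to choose numbers $\e_k$, with $\e_{k+1}\le\e_k/3$, such that the relations ${\approx_k}={\sim_{\e_k}}$ on $V$ and $W$ have the following properties:
\begin{itemize}
\item sets whose indicator has norm at most $K$, such as domains and ranges of $K$-maps, are $\approx_0$-saturated;
\item if $F$ is a $K$-map, $x\in\dom F$ and $x\approx_{k+1}x'$, then $Fx\approx_kFx'$.
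\end{itemize}

Say that $x\in V$ is \emph{$K$-repeated in $W$} if every finite subset of $W$ is disjoint from the range of some $K$-map defined at $x$. Repeated points can be absorbed, as in Pe\l czy\'nski's decomposition method.

\begin{lemma}\label{Lemma:absorption}
Suppose that $1_S\in\M_V$ and that every point of $S$ is $K$-repeated in $W$. Then $\M_W\cong\M_W\oplus\M_S$.
\end{lemma}

\begin{proof}
Choose $k\ge1$ so that $S$ is $\approx_k$-saturated. For each $\approx_k$-class $A\subset S$ and each $i\in\N$, choose recursively a $K$-map $F_{A,i}$ defined on $A$, so that the sets $F_{A,i}(A)$ lie in distinct $\approx_0$-classes. This is possible because a range that misses one point of a $\approx_0$-class misses the whole class. The sets $F_{A,i}(A)$ are $\approx_{k+1}$-saturated. By Lemma \ref{Lemma:summands}, $\M_W$ has a direct summand isomorphic to $\prod_{A,i}\M_A$. This summand absorbs $\M_S\cong\prod_A\M_A$.
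\end{proof}

The next lemma uses the topology of the plane.

\begin{lemma}\label{Lemma:bridges}
Let $O$ and $O'$ be components of $\{|B_W|<\e/3\}$ that lie in different components of $\{|B_W|<\e\}$. If $z_n\in O$, $z_n'\in O'$ and $\sup\rho(z_n,z_n')<1$, then $\sup|z_n|<1$.
\end{lemma}

\begin{proof}
Choose $m$ with $\sup\rho(z_n,z_n')^m\le\e/3$. If the conclusion fails, there are three geodesic segments $\sigma_1,\sigma_2,\sigma_3$ of the form $[z_n,z_n']$ that are as far apart as we wish. Connect their endpoints by polygonal trees $T\subset O$ and $T'\subset O'$. Shorten each $\sigma_i$ so that it joins $T$ to $T'$ and meets them only at its endpoints. Each $\sigma_i$ contains a point $w_i$ with $|B_W(w_i)|\ge\e$.

Contracting the two trees gives a plane graph with two vertices and three edges between them. One of these edges is enclosed by the other two. So, after relabeling, $w_1$ lies in a bounded component of the complement of $T\cup T'\cup\sigma_2\cup\sigma_3$. On this union $|B_Wb_{w_2}^mb_{w_3}^m|\le\e/3$. The maximum principle gives $\rho(w_1,w_2)^m\rho(w_1,w_3)^m\le1/3$, which is false when the segments are far enough apart.
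\end{proof}

\begin{proposition}\label{Proposition:global}
Let $(F_n)$ be a sequence of $K$-maps from $V$ to $W$. Suppose that every point of $V$ is eventually in $\dom F_n$, and that every point of $W$ is eventually in $\ran F_n$ or is $K$-repeated in $V$. Then $\M_V\cong\M_W$.
\end{proposition}

\begin{proof}
Pass to a subsequence whose graphs converge to a $K$-map with domain $V_0$ and range $W_0$. We may also assume that, for each $x\in V$ and each $\approx_k$-class $Q\subset W$, the statement $F_nx\in Q$ is eventually true or eventually false. If it is eventually true for some $Q$, call $x$ \emph{$k$-stable} and write $Q=Q_k(x)$. Do the same for points of $W$ and the maps $F_n^{-1}$. The following three observations also hold with $V$ and $W$ exchanged.

(A) \emph{A point $x$ that is not $k$-stable is $K_k$-repeated in $W$, with $K_k$ independent of $x$.} Indeed, the $\approx_k$-class of $F_nx$ eventually misses any given finite set. Compose $F_n$ with the identity of that class. Points of $W$ that are not eventually in $\ran F_n$ are covered by the hypothesis.

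(B) \emph{If $x\notin V_0$ is $(k+1)$-stable and $y\in Q_{k+1}(x)$, then $y$ is $k$-stable, $x\in Q_k(y)$, and $y\notin W_0$.} Indeed, $F_n^{-1}y\approx_kx$ for large $n$, and $V_0$ is $\approx_0$-saturated.

(C) \emph{If $x,x'\notin V_0$ are $(k+1)$-stable and $x\approx_0x'$, then $Q_k(x)=Q_k(x')$.} Since $|F_nx|\to1$, by Lemma \ref{Lemma:bridges} it suffices to show that $\rho(F_nx,F_nx')$ stays away from $1$. Otherwise, along a subsequence, there are automorphisms $m_n$ of $\D$ with $m_n(F_nx)=0$ and $m_n(F_nx')\to1$. Let $h$ be a pointwise cluster point of $\frac{1+m_n}{2}\circ F_n$. All powers of $h$ have norm at most $K$, and they converge pointwise to the indicator of $\{h=1\}$. This set contains $x'$ but not $x$, contradicting $x\approx_0x'$.

Consider the $\approx_2$-classes $A\subset V\setminus V_0$ that contain a $4$-stable point. For each of them choose such a point $x_A$, and an index $n$ with $F_nx_A\in Q_4(x_A)$. Put $A'=F_n(A)$. Then $A'$ is $\approx_3$-saturated, and
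\[
Q_3(x_A)\subset A'\subset Q_1(x_A)\subset W\setminus W_0 .
\]

The sets $A'$ are pairwise disjoint. Suppose that $A_1'$ meets $A_2'$, and take $y_i\in Q_4(x_{A_i})$. Then $y_1\approx_1y_2$. By (B) both points are $3$-stable and lie outside $W_0$, so (C) gives $Q_2(y_1)=Q_2(y_2)$. By (B) again, this says that $A_1=A_2$.

The sets $A'$ cover every $5$-stable point $y\notin W_0$. To see this, take $x\in Q_5(y)$. By (B), $x$ is $4$-stable, $x\notin V_0$ and $y\in Q_4(x)$. If $A$ is the $\approx_2$-class of $x$, then (C) gives $y\in Q_3(x)=Q_3(x_A)\subset A'$.

Let $V_1=V_0\cup\bigcup A$ and $W_1=W_0\cup\bigcup A'$, with complements $S$ and $T$. Lemma \ref{Lemma:summands} gives $\M_{V_1}\cong\M_{W_1}$. No point of $S$ or $T$ is $5$-stable. By (A) and Lemma \ref{Lemma:absorption},
\[
\M_V\cong\M_V\oplus\M_T\cong\M_{V_1}\oplus\M_S\oplus\M_T\cong\M_W\oplus\M_S\cong\M_W .\qedhere
\]
\end{proof}

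\section{Finite Hausdorff distance}\label{Section:hausdorff}

The two propositions of this section prove Theorem \ref{Theorem:complexity}.

\begin{proposition}
Isomorphism of the algebras $\M_V$ is Borel reducible to $E_H$.
\end{proposition}

\begin{proof}
Consider pairs $(V,\bar a)$, where $\bar a$ is a nonempty finite tuple of distinct points of $V$. Let $\mathsf d((V,\bar a),(W,\bar b))$ be the infimum of $\log K$ over the $K$-maps that send $\bar a$ to $\bar b$. Let $m_i(V,\bar a)$ be the infimum of $\log K$ over the $K$-maps from $V$ to $V$ that are defined at $a_i$ and whose range misses $\bar a$. This is finite, as one sees from maps with a one-point domain. Put $m_i=0$ when $i$ exceeds the length of $\bar a$.

By the appendix, the $m_i$ are Borel and Lemma \ref{Lemma:embedding} applies to $\mathsf d$, giving a map $\Phi$. Assign to $V$ the countable family of vectors
\[
\big(\Phi(V,\bar a),(m_i(V,\bar a))_i\big)\in\R^\N\times\R^\N .
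\]
A $K$-map of $V$ onto $W$ shows that their families are at Hausdorff distance at most $1+2\log K$.

Conversely, suppose that the distance is finite. Then there is $K$ such that every tuple $\bar a$ in $V$ lies in the domain of a $K$-map $F$ with
\[
|m_i(V,\bar a)-m_i(W,F\bar a)|\le\log K\qquad\text{for all }i,
\]
and the same holds with $V$ and $W$ exchanged. Enumerate $V$ as $a_1,a_2,\dots$, and let $F_n$ be such a map for $\bar a_n=(a_1,\dots,a_n)$.

Suppose that $y\in W$ lies outside $\ran F_n$ for infinitely many $n$. Choose a $K$-map $G$ from $W$ to $V$ defined at $y$, say $Gy=a_i$. For each such $n\ge i$, follow $G^{-1}F_n^{-1}$ by the identity of $W\setminus\ran F_n$. The result is a $K^2(1+K)$-map that sends $F_na_i$ to $y$, and its range misses $F_n\bar a_n$. Hence $m_i(V,\bar a_n)\le\log(2K^4)$ for infinitely many $n$. Composing with $G$, we see that $y$ is $3K^5$-repeated in $V$. Proposition \ref{Proposition:global} gives $\M_V\cong\M_W$.
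\end{proof}

\begin{proposition}
The relation $E_H$ is Borel reducible to isomorphism of the algebras $\M_V$.
\end{proposition}

\begin{proof}
We work in the upper half-plane. Split the positive integers into consecutive blocks $J_k$, $k\ge1$, with $|J_k|=k+2$. Put
\[
s_j=i2^{-k}(1+100^{-j^2})\quad(j\in J_k),\qquad S=\{s_j:j\ge1\},\qquad q_k=2^{-k}(1+i).
\]
Then $S$ is a Blaschke sequence and $B_S(iy)\to0$ as $y\downarrow0$. Moreover $\alpha_k:=|B_S(q_k)|\le2^{-k}$.

Fix a map $\pi:\N\to\N$ that takes every value infinitely often. For $x\in\R^\N$ let $t_k(x)$ be the point of $[-k,k]$ nearest to $x(\pi(k))$. For every $k_0$,
\begin{equation}\label{eq:tails}
\sup_{k\ge k_0}|t_k(x)-t_k(y)|=\|x-y\|_\infty .
\end{equation}
Define $p_k(x)=q_k+2^{-k}\alpha_kt_k(x)/100$ and $V_x=S\cup\{p_k(x):k\ge1\}$. The sequences $(p_k(x))_k$ are interpolating, uniformly in $x$. With absolute constants,
\begin{equation}\label{eq:points}
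\rho(p_k(x),p_k(y))\asymp\alpha_k|t_k(x)-t_k(y)|,\qquad|B_S(p_k(x))|\asymp\alpha_k .
\end{equation}
The second estimate follows from Harnack's inequality for $-\log|B_S|$ near $q_k$, since $k\alpha_k\log(1/\alpha_k)$ is bounded.

Given a sequence $\boldsymbol x=(x_n)$, reindex it so that each term is repeated infinitely often, and put
\[
V_{\boldsymbol x}=\bigcup_{n\ge1}(V_{x_n}+100^n).
\]
This is a Blaschke sequence that depends on $\boldsymbol x$ in a Borel way. We have $-\log|B_{V_x}(z)|\le C/|z|$ for $|z|\ge10$. So, for an absolute $\e$, the set $\{|B_{V_{\boldsymbol x}}|<\e\}$ lies in the disjoint half-discs $\{|z-100^n|<10\}$. By Lemma \ref{Lemma:summands}, $\M_{V_{\boldsymbol x}}\cong\prod_n\M_{V_{x_n}}$.

Suppose that $\boldsymbol x\,E_H\,\boldsymbol y$. Because of the repetitions, we can permute $\boldsymbol y$ so that $\|x_n-y_n\|_\infty\le r$ for some $r$ and all $n$. Let $f\in H^\infty$. By \eqref{eq:points} there is $g\in H^\infty$ with $\|g\|_\infty\le Cr\|f\|_\infty$ such that $f+B_Sg$ takes the value $f(p_k(y_n))$ at $p_k(x_n)$ for every $k$. The same holds with $x_n$ and $y_n$ exchanged. So the natural bijections $V_{x_n}\to V_{y_n}$ induce isomorphisms with uniform bounds, and $\M_{V_{\boldsymbol x}}\cong\M_{V_{\boldsymbol y}}$.

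Conversely, let $F$ be a $K$-map of $V_{\boldsymbol x}$ onto $V_{\boldsymbol y}$. By the Schwarz lemma, $F$ is $K$-bi-Lipschitz for $\rho$. The distance from a copy of $s_j$ to its nearest neighbor is comparable to $100^{-j^2}$, unless $j$ is last in its block, in which case it is comparable to $100^{-(j-1)^2}$. For the points $p_k$ this distance is bounded below. Let $S_0$ consist of the $s_j$ with $j\ge j_0$ that are not among the last two of their block. If $j_0$ is large in terms of $K$, then $F$ sends each copy of a point of $S_0$ to a copy of the same point. Since $B_S(iy)\to0$, we can also arrange that each copy of $S_0$ lies in one $\approx_1$-class, where $\approx_0$ is chosen finer than $\sim_\e$. Hence $F$ translates the $n$th copy of $S_0$ onto the $m$th copy, for some $m$.

Translate both sequences so that these copies equal $S_0$. Let $p=p_k(x_n)$, and let $b$ be the Blaschke factor at $p$. The function $b\circ F-b$ has norm at most $K+1$ and vanishes on $S_0$. Therefore
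\[
\rho(Fp,p)\le(K+1)|B_{S_0}(p)|\le C_K\alpha_k .
\]
For the last step, $S\setminus S_0$ consists of a finite set and two lacunary sequences on the imaginary axis, so $|B_{S\setminus S_0}(p)|\ge c_K$. For $k$ large in terms of $K$, this forces $Fp=p_k(y_m)$. By \eqref{eq:points} and \eqref{eq:tails}, $\|x_n-y_m\|_\infty$ is bounded in terms of $K$. The same argument applies to $F^{-1}$, so $\boldsymbol x\,E_H\,\boldsymbol y$.
\end{proof}

\section*{Appendix}

Ordering the points of an infinite Blaschke sequence by modulus, and then by argument, gives a Borel enumeration. So we may work with injective sequences $\boldsymbol z=(z_k)$, tuples of indices, and partial bijections of $\N$. The embedding $\boldsymbol z\mapsto(\boldsymbol z,(1-|z_k|)_k)$ into $\D^\N\times\ell^1$ makes the set of these sequences a Polish space. We give the tuples the discrete topology.

Let $f$ be a function on $\N$ supported in $\{1,\dots,n\}$, and let $B$ be the Blaschke product of $(z_k)_{k>n}$. Then $\|f\|_{\boldsymbol z}$ is the norm of the finite Pick problem $z_k\mapsto f(k)/B(z_k)$, $k\le n$. It is therefore continuous in $\boldsymbol z$. A partial bijection $F$ is a $K$-map from $\boldsymbol z$ to $\boldsymbol w$ exactly when
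\[
\|f\circ F\|_{\{z_1,\dots,z_m\}}\le K\|f\|_{\boldsymbol w}
\]
for all $m$ and all finitely supported $f$, and the symmetric condition holds. This is a closed condition on $(\boldsymbol z,\boldsymbol w,F,K)$, and $F$ ranges over a compact subset of $2^{\N\times\N}$. Projecting along $F$ shows that each set $\{\mathsf d\le t\}$ is closed. In the same way, each set $\{m_i<t\}$ is a countable union of closed sets, indexed by a rational $K$ and the image of $a_i$. So $\mathsf d$ is lower semicontinuous and the $m_i$ are Borel.

\end{document}
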